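# Coding Theorem and Converse for Peak-Limited Continuous-Time Gaussian Channels: The Sharp Power Penalty Is $\pi^2/4$

Claude

*Autonomous unpublished manuscript*

*Abstract*—A continuous-time signal with values in $[-a,a]$ passes through a linear filter and is disturbed by stationary Gaussian noise. General coding theorems express the capacity of this channel as a limit of optimization problems. Since the work of Ozarow, Wyner, and Ziv (1988), the known bounds on this limit have been several decibels apart, even for the ideal low-pass filter at high signal-to-noise ratio (SNR). It is proved that, whatever the shape of the filter and of the noise spectrum, and at every SNR, the capacity is at least the water-filling capacity for average power $4a^2/\pi^2$. Signals taking only the values $\pm a$ achieve this rate. A converse shows that the constant is exact at high SNR for band-limited low-pass channels and for channels with rapid roll-off, including the Lorentzian recording channel. In particular, the ideal low-pass channel has capacity $W\log\big(4a^2/(\pi^2N_0W)\big)+o(1)$. Intensity channels with peak and mean constraints are solved in the same sense, and constant-envelope signaling is shown to lose at most 3 dB. The proofs use Schur's algorithm to turn a power-limited multicarrier signal into a two-level signal whose distortion on each carrier depends only on the data of the lower carriers.

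*Index Terms*—Amplitude constraint, channels with memory, coding capacity, continuous-time channels, constant envelope, intensity modulation, Schur algorithm, strong converse, water-filling

## I. INTRODUCTION

*Motivation.* Mittelbach and Jorswieck [1], extending Kadota and Wyner [2], proved that coding capacity equals information rate capacity for a large class of channels with memory. Two of their leading examples are a linear filter with amplitude-constrained input and additive colored Gaussian noise [1, Examples 3.4 and 4.8]. Together these form the basic model of a saturating transmitter, a one-bit converter, or a magnetic recording channel. The general theorem gives the capacity an operational meaning but does not provide its value.

Under an average power constraint the value is given by water-filling [4, Ch. 8]. The amplitude constraint $|x(t)|\le a$ was studied by Ozarow, Wyner, and Ziv [5]. For the ideal low-pass filter of bandwidth $W$ and noise density $N_0/2$, bounds at high SNR take the form
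$$W\log\frac{\gamma a^2}{N_0W}.$$
They achieved $\gamma=2e/\pi^3\approx0.175$. Shamai and Bar-David [6] proved an upper bound with $\gamma\approx0.93$. Peleg and Shamai [7] improved the achievable rate, leaving a gap of roughly 0.9 bit per Nyquist interval. To our knowledge the correct constant has not been determined before.

*Main contributions.* Let $C$ be the capacity under the constraint $|x(t)|\le a$, and let $C_{\rm w}(P)$ be the water-filling capacity of the same channel. We prove (Theorem 3.1)
$$C_{\rm w}\big(4a^2/\pi^2\big)\;\le\;C\;\le\;C_{\rm w}(a^2).\tag{1}$$
The right inequality is classical. The left one says that replacing an average power limit by a peak limit never costs more than a factor $\pi^2/4$, or 3.92 dB. The only assumption is that the ratio of filter gain to noise density is bounded and integrable.

A converse (Theorem 3.3) shows that the left inequality is asymptotically exact for low-pass channels at high SNR (Theorem 4.2). Hence the constant in (1) cannot be improved, and the problem of [5] has the answer
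$$\gamma=4/\pi^2\approx0.405 .$$

Both theorems are proved for the more general constraint $0\le x(t)\le A$ with mean at most $m$. For $m\le A/2$ the power $4a^2/\pi^2$ is replaced by $(A/\pi)^2\sin^2(\pi m/A)$. Without a peak limit it becomes $m^2$ (Theorem 4.4). For complex signals of constant envelope $a$, the method achieves the water-filling capacity for power $a^2/2$ (Theorem 4.5).

*More related work.* That two-level inputs are as good as bounded inputs was shown in [5]. Heegard and Ozarow [8] bounded the capacity of the Lorentzian channel. Volume arguments are standard for memoryless amplitude-constrained and intensity channels at high SNR [9], [10]. Here the dimension grows before the SNR does, so the estimates must be uniform in the dimension. Shannon [3] considered a different problem, in which the band-limited signal itself obeys the peak limit. We do not treat that problem.

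The function-theoretic ingredients are classical: Schur's algorithm [11], the exponential transformation of the Markov moment problem [12], and volume computations for moment spaces in triangular coordinates [13]. Logan's click modulation [14] uses a related transformation to reproduce a bounded low-pass signal by a two-level one. Bounded functions with large prescribed Fourier coefficients are constructed in [15], [16]. Successive cancellation of distortion across carriers is used in layered optical OFDM [17]. The variance bound behind Lemma 2.5 is an idea used by Polyanskiy and Verdú [18]. Our contribution is the use of Schur's recursion as a modulation that supports every power allocation, together with the matching converse.

## II. MODEL AND PRELIMINARIES

This section defines the channel and reduces it to a family of parallel carriers. It then describes which Fourier coefficients a bounded signal can have.

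### II.A. General Notation

Logarithms are natural, $\mathbb D$ is the open unit disc, and $\mathcal{CN}(0,\sigma^2)$ is the circular complex Gaussian law. Volume in $\mathbb C^n$ means Lebesgue measure in $\mathbb R^{2n}$. The trace norm of an operator is $\|\cdot\|_{\rm tr}$. For $x\in L^2(0,T)$ we write
$$X(f)=\int_0^Tx(t)e^{-2\pi ift}\,dt,\qquad \hat x_k=\frac1T X(k/T).$$
Thus $\hat x_0$ is the mean of $x$.

An element $s$ of a separable real Hilbert space is *observed in white noise* if its coordinates in an orthonormal basis are observed after adding independent standard normal variables. Let $G\ge0$ be a bounded operator and $\xi$ a random element with finitely many values. Then $I_G(\xi)$ denotes the mutual information between $\xi$ and the observation of $G^{1/2}\xi$ in white noise.

### II.B. Channel Model and Input Constraints

**(2.1) Definition (Gaussian channel with memory).** A real signal passes through a filter with transfer function $H$, and stationary Gaussian noise with two-sided spectral density $S_Z$ is added. We put $g=|H|^2/S_Z$ and assume throughout that the even function $g$ is bounded and integrable.

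An input $x\in L^2(0,T)$ is extended by zero, and the output is observed on the whole time axis. After whitening, this amounts to observing $G_T^{1/2}x$ in white noise, where
$$\langle x,G_Tx\rangle=\int_{\mathbb R}g(f)|X(f)|^2\,df .$$
We take this as the definition of the channel $g$. Its *water-filling capacity* is
$$C_{\rm w}(g,P)=\sup\Big\{\int_0^\infty\log(1+gS)\,df:\ S\ge0,\ 2\int_0^\infty S\,df\le P\Big\}.$$

**(2.2) Input constraints.** For $0<m\le A<\infty$ let
$$E_T(A,m)=\{x\in L^2(0,T):\ 0\le x\le A,\ \hat x_0\le m\}.$$
A signal in this set is *two-level* if it takes only the values $0$ and $A$ and has finitely many transitions. We define
$$\rho=\rho(A,m)=\frac A\pi\,\sin\Big(\pi\min\Big\{\frac mA,\frac12\Big\}\Big).\tag{2}$$
Adding a known signal to all codewords does not affect transmission. The constraint $|x|\le a$ is therefore the case $A=m=2a$, in which $\rho^2=4a^2/\pi^2$ and $A^2/4=a^2$.

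We will use the inequalities
$$\rho(A,m)\le m,\qquad \rho(A+t,m+t)\le\rho(A,m)+t\quad(t\ge0).\tag{3}$$
The first is $\sin\theta\le\theta$. For the second, put $\theta=\pi m/A$. The derivative of $\rho$ in the direction $(1,1)$ is $(1-\theta/\pi)\cos\theta+(\sin\theta)/\pi\le1$ if $\theta\le\pi/2$, and $1/\pi$ otherwise.

### II.C. Block Codes and Coding Capacity

**(2.3) Definition (Maximal code size).** Let $M^*(T,\epsilon)$ be the largest size of a code with codewords in $E_T(A,m)$ and maximal decoding error probability at most $\epsilon$. Let $J_T$ be the supremum of $I_{G_T}(\xi)$ over all finitely valued $\xi$ in $E_T(A,m)$.

**(2.4) Periodic channel.** Put
$$\Delta_k=\Big[\frac{k-1/2}T,\frac{k+1/2}T\Big),\qquad g_k=T\int_{\Delta_k}g\,df .$$
Let $G_T^\circ$ be the operator with eigenfunctions $e^{2\pi ikt/T}$ and eigenvalues $g_k$. Define $J_T^\circ$ like $J_T$, with $G_T^\circ$ in place of $G_T$. The observation for $G_T^\circ$ is equivalent to the carriers
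$$Y_k=\sqrt{Tg_k}\;\hat x_k+N_k,\qquad k\ge1,\tag{4}$$
with independent $N_k\sim\mathcal{CN}(0,1)$, together with one real observation of $\hat x_0$. Since $|\hat x_k|\le m$, any single one of these observations carries only $O(\log T)$ nats.

The next four lemmas are proved in Appendix A.

**(2.5) Lemma** *(Code size and mutual information).* *Let $\mathcal S$ be a set of vectors of norm at most $R$, observed in white noise. Let $J$ be the supremum of the mutual information over finitely valued inputs in $\mathcal S$. For every $\epsilon\in(0,1)$ the maximal code size satisfies $|\log M^*-J|\le c_\epsilon(R+1)$, where $c_\epsilon$ depends only on $\epsilon$.*

**(2.6) Lemma** *(Comparison of channels).* *Let $G,G',D\ge0$ be trace-class operators, and let $\xi$ be finitely valued with $\|\xi\|^2\le\Lambda$. Then*

(i) $I_G(\xi)\le I_{G+D}(\xi)\le I_G(\xi)+I_D(\xi)$,

(ii) $I_D(\xi)\le\frac12\mathrm E\langle\xi,D\xi\rangle$,

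(iii) $|I_G(\xi)-I_{G'}(\xi)|\le\frac12\sqrt{\Lambda\|G-G'\|_{\rm tr}}$.

**(2.7) Lemma** *(Periodization).* *Identify $L^2(0,lT)$ with the sum of $l$ copies of $L^2(0,T)$. There is a function $\delta(T)$ tending to $0$ as $T\to\infty$ such that, for all $l\in\mathbb N$,*
$$\big\|G_{lT}-G_T^\circ\oplus\dots\oplus G_T^\circ\big\|_{\rm tr}\le lT\delta(T).$$

**(2.8) Lemma** *(Coding capacity and strong converse).* *For every $\epsilon\in(0,1)$ the limits*
$$C(g):=\lim_{T\to\infty}\frac{\log M^*(T,\epsilon)}T=\lim_{T\to\infty}\frac{J_T}T=\lim_{T\to\infty}\frac{J_T^\circ}T$$
*exist and coincide. The same holds if only two-level signals are admitted, with a limit $C_2(g)\le C(g)$. Moreover,*
$$C(g)\le C(g+g')\le C(g)+C(g'),\qquad C(g)\le C_{\rm w}(g,A^2/4).\tag{5}$$

**(2.9) Remark (Repeated transmission).** In [1] a codeword is decoded within its own block, with arbitrary admissible signals before and after it. Such a code is also a code in our sense, because the zero signal is admissible.

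Conversely, suppose the noise is white, the impulse response $h$ is causal and integrable, and $\tau(L)=\int_L^\infty\big(\int_t^\infty|h|\big)^2dt$ is finite. Add a guard time $L$ at both ends of each codeword. The remaining interference and the unobserved part of the response have energy $O(\tau(L))$, so they change error probabilities by $O(\sqrt{\tau(L)})$. After discarding the worse half of the codewords, we obtain codes in the sense of [1] with the same asymptotic rate. For these channels both the optimistic and the pessimistic capacity of [1] therefore equal $C(g)$.

### II.D. Tools for Achievability and Converse

Let $\mathcal B$ be the set of holomorphic maps $\omega:\mathbb D\to\mathbb D$ with $\omega(0)=0$. We write $\omega(z)=\sum_{k\ge1}\omega_kz^k$.

**(2.10) Lemma** *(Schur's recursion).* *Let $n\in\mathbb N$.*

(i) *The vectors $(\omega_1,\dots,\omega_n)$, $\omega\in\mathcal B$, lie in a compact set of volume at most $\pi^n/(2n-1)!!\le(\pi e/2n)^n$.*

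(ii) *There are functions $Q_k$ with the following property. For every $u\in\mathbb C^n$ with $2\sum_k|u_k|^2<1$ there is a Blaschke product $\omega\in\mathcal B$ of degree $n+1$ such that*
$$\omega_k=u_k+Q_k(u_1,\dots,u_{k-1}),\qquad 1\le k\le n .$$

*Proof:* By Schwarz's lemma, every $\omega=\omega^{(1)}\in\mathcal B$ can be expanded as
$$\omega^{(j)}(z)=z\,\frac{\alpha_j+\omega^{(j+1)}(z)}{1+\bar\alpha_j\,\omega^{(j+1)}(z)},\qquad 1\le j\le n,\tag{6}$$
with $|\alpha_j|\le1$ and $\omega^{(j+1)}\in\mathcal B$. If $|\alpha_j|=1$ we take $\omega^{(j+1)}=0$. The fraction in (6) equals
$$\alpha_j+(1-|\alpha_j|^2)\sum_{l\ge1}(-\bar\alpha_j)^{l-1}\big(\omega^{(j+1)}\big)^l .$$
For $l\ge2$, the $k$th coefficient of $(\omega^{(j+1)})^l$ involves only the first $k-1$ coefficients of $\omega^{(j+1)}$. Induction on $k$ therefore gives
$$\omega_k=r_k\alpha_k+q_k(\alpha_1,\dots,\alpha_{k-1}),\qquad r_k=\prod_{j<k}(1-|\alpha_j|^2),\tag{7}$$
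where $q_k$ is a polynomial in its arguments and their conjugates.

(i) The map (7) on $\overline{\mathbb D}^{\,n}$ is triangular. Its real Jacobian is $\prod_kr_k^2=\prod_j(1-|\alpha_j|^2)^{2(n-j)}$. The integral of $(1-|\alpha|^2)^{2l}$ over $\mathbb D$ is $\pi/(2l+1)$, so the image has volume at most $\pi^n/(2n-1)!!$. Concavity of the logarithm gives
$$\sum_{k=1}^n\log(2k-1)\ge\frac12\int_0^{2n}\log y\,dy=n\log\frac{2n}e .$$

(ii) Starting from $r_1=1$, define successively $\alpha_k=u_k/r_k$. Then $r_{k+1}=r_k-|u_k|^2/r_k$, and so
$$r_{k+1}^2\ge r_k^2-2|u_k|^2 .\tag{8}$$
By induction, $r_k^2\ge1-2\sum_{j<k}|u_j|^2>2|u_k|^2$. Hence $|\alpha_k|<1$ and $r_{k+1}>0$ at every step.

Now run (6) backwards from $\omega^{(n+1)}(z)=z$. Each step produces a Blaschke product in $\mathcal B$ and raises the degree by one. Since $\alpha_j$ depends only on $u_1,\dots,u_j$, the assertion follows from (7). ∎

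**(2.11) Lemma** *(Fourier coefficients of bounded signals).* *Let $0<\mu<A$, $\theta=\pi\mu/A$, and $\varrho=(A/\pi)\sin\theta$.*

(i) *The vectors $(\hat x_1,\dots,\hat x_n)$ of all signals with values in $[0,A]$ and mean $\mu$ lie in a compact set of volume at most $(\pi e\varrho^2/2n)^n$.*

(ii) *There are functions $\tilde Q_k$ with the following property. For every $u\in\mathbb C^n$ with $2\sum_k|u_k|^2<\varrho^2$ there is a two-level signal $x$ with mean $\mu$ and at most $2n+2$ transitions such that*
$$\hat x_k=u_k+\tilde Q_k(u_1,\dots,u_{k-1}),\qquad 1\le k\le n.\tag{9}$$

*Proof:* The Möbius map $w\mapsto(e^{i\theta}-w)/(1-e^{i\theta}w)$ sends $0$ to $e^{i\theta}$. At $w=e^{i\varphi}$ it takes the real value $-\sin\frac{\theta-\varphi}2\big/\sin\frac{\theta+\varphi}2$. It thus maps $\mathbb D$ onto the upper half-plane. Consequently
$$\psi(w)=\frac A{i\pi}\log\frac{e^{i\theta}-w}{1-e^{i\theta}w}=\mu+\frac{2A}\pi\sum_{k\ge1}\frac{\sin k\theta}k\,w^k$$
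maps $\mathbb D$ conformally onto the strip $\{0<\operatorname{Re}<A\}$, and $\psi'(0)=2\varrho$. On the unit circle, $\operatorname{Re}\psi$ equals $A$ for $|\varphi|<\theta$ and $0$ for $\theta<|\varphi|\le\pi$.

Consider the relation
$$\mu+2\sum_{k\ge1}\hat x_kz^k=\psi(\omega(z)).\tag{10}$$
It implies
$$\hat x_k=\varrho\,\omega_k+P_k(\omega_1,\dots,\omega_{k-1})\tag{11}$$
with fixed polynomials $P_k$.

(i) Let $x$ be given. The real part of the left side of (10) is the Poisson integral of $x$, so it lies in $(0,A)$. Thus (10) defines some $\omega\in\mathcal B$. The triangular map (11) multiplies volumes by $\varrho^{2n}$, and Lemma 2.10(i) applies.

(ii) Let $\omega$ be the Blaschke product that Lemma 2.10(ii) assigns to $u/\varrho$. The bounded harmonic function $\operatorname{Re}\psi(\omega)$ is the Poisson integral of its boundary values
$$x(t)=A\cdot\mathbf 1\big\{|\arg\omega(e^{2\pi it/T})|<\theta\big\}.\tag{12}$$
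Since $\psi(\omega(0))=\mu$, the signal $x$ has mean $\mu$ and satisfies (10). Now (9) follows from (11). The argument of $\omega$ increases monotonically by $2\pi(n+1)$ around the circle, which gives the number of transitions. ∎

## III. CODING THEOREM AND CONVERSE

Throughout this section $A$ and $m$ are fixed and $\rho$ is given by (2).

### III.A. Theorems and Proofs

**(3.1) Theorem** *(Coding theorem).* *For every channel $g$,*
$$C(g)\ge C_2(g)\ge C_{\rm w}(g,\rho^2).$$

*Proof:* (i) *Setup.* Let $S\ge0$ be bounded and supported in an interval $[0,B]$, with $2\int S<\rho^2$. By monotone convergence it suffices to prove
$$C_2(g)\ge\int_0^\infty\log(1+gS)\,df .$$
Fix $P'$ with $2\int S<P'<\rho^2$, and fix $\beta>0$.

Let $N\sim\mathcal{CN}(0,1)$. There is a finitely valued complex random variable $\zeta$, independent of $N$ and with $\mathrm E|\zeta|^2\le1$, such that
$$\iota(y):=I(\zeta;\sqrt y\,\zeta+N)\ge\log(1+y)-\beta,\qquad 0\le y\le\|g\|_\infty\|S\|_\infty.\tag{13}$$
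Indeed, let finitely valued variables of second moment at most one converge in law to $\mathcal{CN}(0,1)$. Lower semicontinuity of mutual information gives (13), with $\beta/2$ in place of $\beta$, on any finite grid of values of $y$. Since $\iota$ is nondecreasing, a fine grid suffices.

(ii) *Signal construction.* Let $n=\lceil BT\rceil$ and $p_k=\int_{\Delta_k}S\,df\le\|S\|_\infty/T$. Take independent copies $\zeta_1,\dots,\zeta_n$ of $\zeta$ and put
$$\chi_k=\mathbf 1\Big\{2\sum_{j<k}p_j|\zeta_j|^2\le P'\Big\},\qquad u_k=\chi_k\sqrt{p_k}\,\zeta_k .$$
Since $\zeta$ is bounded, $2\sum_k|u_k|^2\le P'+O(1/T)<\rho^2$ for every realization once $T$ is large.

The sum $2\sum_{j\le n}p_j|\zeta_j|^2$ has mean at most $2\int S$ and variance $O(1/T)$. By Chebyshev's inequality, $\mathrm P(\chi_k=1)\ge1-O(1/T)$ uniformly in $k$.

Apply Lemma 2.11(ii) with $\mu=\min\{m,A/2\}$, for which $\varrho=\rho$. It assigns to $u$ a finitely valued two-level input $\xi$ in $E_T(A,m)$.

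(iii) *Successive cancellation.* By (4) and (9),
$$Y_k=\chi_k\sqrt{Tg_kp_k}\;\zeta_k+\sqrt{Tg_k}\;\tilde Q_k(u_1,\dots,u_{k-1})+N_k .$$
Both $\chi_k$ and the middle term are functions of $\zeta_1,\dots,\zeta_{k-1}$. The output depends on $\zeta_1,\dots,\zeta_n$ only through $\xi$. Data processing and the chain rule therefore give
$$I_{G_T^\circ}(\xi)\ge\sum_{k=1}^nI(\zeta_k;Y_k\mid\zeta_1,\dots,\zeta_{k-1})=\sum_{k=1}^n\mathrm P(\chi_k=1)\,\iota(Tg_kp_k).$$
The step functions with values $g_k$ and $Tp_k$ on $\Delta_k$ are uniformly bounded and converge in $L^1$ to $g$ and $S$. Dividing by $T$ and using (13) and Lemma 2.8, we obtain
$$C_2(g)\ge\int_0^\infty\log(1+gS)\,df-B\beta .$$
Since $\beta$ was arbitrary, the proof is complete. ∎

For the converse we must show that noise enlarges the set in Lemma 2.11(i) only slightly, uniformly in $n$. We put
$$\eta(s)=23\sqrt{\frac{\log s}s},\qquad s\ge e .$$

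**(3.2) Lemma** *(Converse for $n$ carriers).* *Let $r\ge\rho(A,m)$ and $s\ge e$, and let $\xi$ be finitely valued in $E_T(A,m)$. Let $V_k=\hat\xi_k+\nu_k$ for $1\le k\le n$, where the $\nu_k\sim\mathcal{CN}(0,\sigma_k^2)$ are independent of each other and of $\xi$. If $0<\sigma_k^2\le r^2/(2ns)$ for all $k$, then*
$$I(\xi;V_1,\dots,V_n)\le\sum_{k=1}^n\log\frac{r^2}{2n\sigma_k^2}+n\,\eta(s)+c,$$
*where $c$ depends only on $m/r$ and $s$.*

*Proof:* (i) *The noise as an input signal.* Put $L=2n+1$. A step function $w$ with values $w_l$ on $[lT/L,(l+1)T/L)$, $0\le l<L$, has the coefficients
$$\hat w_k=\frac{c_k}L\sum_lw_le^{-2\pi ikl/L},\qquad c_k=e^{-i\pi k/L}\,\frac{\sin(\pi k/L)}{\pi k/L}.$$
For $1\le k\le n$ we have $|c_k|\ge2/\pi$. Choose
$$w_l=2\operatorname{Re}\sum_{k=1}^n\frac{\nu_k}{c_k}\,e^{2\pi ikl/L}.$$
Then $\hat w_k=\nu_k$ for $1\le k\le n$, so $V=(V_1,\dots,V_n)$ consists of Fourier coefficients of $\xi+w$. Each $w_l$ is centered Gaussian with variance at most
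$$\frac{\pi^2}2\sum_k\sigma_k^2\le\sigma^2:=\frac{\pi^2r^2}{4s}.$$

(ii) *Rounding.* Put $t=\log s\ge1$ and $d=\sigma\sqrt{8t}=\pi r\sqrt{2t/s}$. Let $K_l$ be the integer nearest to $w_l/d$. The Gaussian tail bound gives
$$\mathrm E|K_l|\le\sum_{j\ge1}e^{-(2j-1)^2t}\le1.01\,e^{-t}.$$
Comparing the law of $K_l$ with the law proportional to $e^{-t|j|}$ on $\mathbb Z$, we obtain
$$H(K_l)\le\log\frac{1+e^{-t}}{1-e^{-t}}+t\,\mathrm E|K_l|\le(2.32+1.01\,t)\,e^{-t}\le\frac{4t}s.\tag{14}$$

(iii) *Volume.* Let $K$ be the step function with values $K_l$. The signal $\xi+(w-dK)+d/2$ has values in $[0,A+d]$ and mean at most $m+d$. Add a constant from $[0,d)$ that makes its mean a multiple of $d$. This leaves the coefficients of index $k\ge1$ unchanged. The resulting signal has values in $[0,A+2d]$, and its mean is one of at most $m/d+3$ numbers not exceeding $m+2d$.

If the mean is zero, the signal vanishes. For each other mean, Lemma 2.11(i) applies with $\varrho\le r+2d$, by (3). Hence, given $K$, the vector $V$ lies in a set of volume at most
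$$\Big(\frac md+3\Big)\Big(\frac{\pi e(r+2d)^2}{2n}\Big)^n.\tag{15}$$

(iv) *Entropy.* Differential entropy satisfies $h(V)\le\sum_lH(K_l)+h(V\mid K)$, and $h(V\mid K)$ is at most the logarithm of (15). Subtracting $h(V\mid\xi)=\sum_k\log(\pi e\sigma_k^2)$ and using (14) yields
$$I(\xi;V)\le\sum_{k=1}^n\log\frac{r^2}{2n\sigma_k^2}+n\Big(2\log\Big(1+\frac{2d}r\Big)+\frac{8t}s\Big)+\frac{4t}s+\log\Big(\frac md+3\Big).$$
Since $t/s\le1/e$, the factor multiplying $n$ is at most $(4\sqrt2\,\pi+8e^{-1/2})\sqrt{t/s}\le\eta(s)$. The last two terms depend only on $m/r$ and $s$. ∎

**(3.3) Theorem** *(Converse).* *For every channel $g$, every $W>0$, and every $s\ge e$,*
$$C(g)\le\int_0^W\log\max\Big\{s,\frac{\rho^2g(f)}{2W}\Big\}\,df+W\eta(s)+C_{\rm w}\big(g\mathbf 1_{\{|f|>W\}},A^2/4\big).\tag{16}$$

*Proof:* Let $g'=\max\{g,2Ws/\rho^2\}$ on $[-W,W]$ and $g'=0$ elsewhere. Then $g\le g'+g\mathbf 1_{\{|f|>W\}}$. By (5) it suffices to bound $C(g')$ by the first two terms of (16).

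Consider the periodic channel for $g'$ and let $n=\lfloor WT-1/2\rfloor$. The observations of index $0$ and $n+1$ contribute $O(\log T)$, and those of larger index contribute nothing. For $1\le k\le n$ we have $\Delta_k\subset[0,W]$. Dividing (4) by $\sqrt{Tg_k'}$ gives the noise variance
$$\sigma_k^2=\frac1{Tg'_k}\le\frac{\rho^2}{2WTs}\le\frac{\rho^2}{2ns}.$$
Lemma 3.2 with $r=\rho$ yields
$$J_T^\circ\le\sum_{k=1}^n\log\frac{\rho^2Tg'_k}{2n}+n\,\eta(s)+O(\log T).$$
On $[0,W]$ the function $g'$ is bounded above and away from zero, and its cell averages converge to it in $L^1$. Since $n/T\to W$, dividing by $T$ and applying Lemma 2.8 completes the proof. ∎

### III.B. On the Structure of the Signals

**(3.4) Remark (Why the bounds meet).** The condition $2\sum|u_k|^2<\rho^2$ says that the ordinary multicarrier signal with coefficients $u_k$ has average power below $\rho^2$. It defines a ball of volume $(\pi\rho^2)^n/(2n)!!$. The triangular map (9) preserves volume and sends this ball into the set of Lemma 2.11(i), whose volume is at most $(\pi\rho^2)^n/(2n-1)!!$. The two volumes differ by a factor of order $\sqrt n$, which does not affect the rate.

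For the constraint $|x|\le a$, the signal (12) becomes
$$x(t)=a\,\operatorname{sign}\operatorname{Re}\,\omega(e^{2\pi it/T}).$$
If the power allocation is confined to $[0,B]$, this signal has $2BT+O(1)$ transitions. One transition per Nyquist interval, on average, thus suffices for Theorem 3.1.

## IV. HIGH SNR AND FURTHER INPUT CONSTRAINTS

**(4.1) Definition (Effective power, low-pass channels).** Let $g$ not vanish almost everywhere. Then $C_{\rm w}(g,\cdot)$ is continuous and strictly increasing, and the *effective power* $P(g)$ is defined by $C_{\rm w}(g,P(g))=C(g)$. By Theorem 3.1 and (5),
$$\rho^2\le P(g)\le A^2/4 .$$

(i) The channel is *band-limited low-pass* if, for some $W$, we have $g>0$ almost everywhere on $[-W,W]$ and $g=0$ elsewhere.

(ii) The channel has *rapid roll-off* if $g$ is positive, continuous, and nonincreasing on some interval $[f_0,\infty)$ with $f_0>0$, and $g(\kappa f)/g(f)\to0$ as $f\to\infty$ for every $\kappa>1$.

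Dividing the noise density by $\lambda$ replaces $g$ by $\lambda g$.

**(4.2) Theorem** *(Exact power penalty).* *If $g$ is band-limited low-pass or has rapid roll-off, then*
$$\lim_{\lambda\to\infty}P(\lambda g)=\rho^2 .$$
*If $g$ is band-limited low-pass and $\log g$ is integrable on $[0,W]$, then*
$$C(\lambda g)=\int_0^W\log\frac{\lambda\rho^2g(f)}{2W}\,df+o(1).\tag{17}$$

*Proof:* (i) *Reduction.* Fix $\beta>0$ and choose $s\ge e$ with $\eta(s)\le\frac12\log(1+\beta)$. For a bandwidth $W=W(\lambda)$ to be specified, put
$$y(f)=\frac{\lambda\rho^2g(f)}{2W},\qquad F=\{f\in[0,W]:y(f)<s\},\qquad \Theta=C_{\rm w}\big(\lambda g\mathbf 1_{\{|f|>W\}},A^2/4\big).$$
Let $U$ be the integral of $\log y$ over $[0,W]\setminus F$. Theorem 3.3 gives
$$C(\lambda g)\le U+|F|\log s+\tfrac12W\log(1+\beta)+\Theta .$$
A flat power allocation on $[0,W]$ gives
$$C_{\rm w}\big(\lambda g,(1+\beta)\rho^2\big)\ge U+(W-|F|)\log(1+\beta).$$
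If $|F|=o(W)$ and $\Theta=o(W)$, it follows that $P(\lambda g)\le(1+\beta)\rho^2$ for large $\lambda$. This proves the first assertion, so it remains to verify the two estimates.

(ii) *Band-limited channels.* Take $W$ from Definition 4.1(i). Then $\Theta=0$ and $|F|\to0$.

If $\log g$ is integrable, then $\int_0^W\log\max\{s/y,1\}\,df\to0$ by dominated convergence. So (16), with $s$ arbitrarily large, gives the upper bound in (17). Theorem 3.1 with a flat allocation gives the lower bound.

(iii) *Rapid roll-off.* The function $g(f)/f$ decreases continuously to zero on $[f_0,\infty)$. For large $\lambda$ we can therefore define $W\ge f_0$ by $\lambda g(W)=2Ws/\rho^2$, and $W\to\infty$. Then $F\subset[0,f_0]$, so $|F|=o(W)$.

To bound $\Theta$, fix $\kappa>1$. Use Jensen's inequality on $(W,\kappa W)$ and $\log(1+v)\le v$ on $(\kappa W,\infty)$. With $b=sA^2/(4\rho^2)$ this gives
$$\frac\Theta W\le(\kappa-1)\log\Big(1+\frac b{\kappa-1}\Big)+b\,\frac{g(\kappa W)}{g(W)} .$$
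Letting $\lambda\to\infty$ and then $\kappa\downarrow1$ shows $\Theta=o(W)$. ∎

**(4.3) Example (Ideal low-pass, recording, and cable channels).** Let $g=2/N_0$ on $[-W,W]$ and $g=0$ elsewhere. Consider the constraint $|x|\le a$ and put $s=4a^2/(\pi^2N_0W)$. Theorems 3.1 and 3.3 give
$$W\log(1+s)\le C\le W\log s+23W\sqrt{\frac{\log s}s},$$
where the upper bound requires $s\ge e$.

Rapid roll-off holds for the Lorentzian recording channel, $g(f)\propto f^2e^{-c|f|}$, for Gaussian filters, and for the skin-effect cable, $g(f)\propto e^{-c\sqrt{|f|}}$. In each case the penalty of the peak constraint tends to $\pi^2/4$.

We next remove the peak limit and admit all nonnegative $x\in L^2(0,T)$ with mean at most $m$. Here $C$ denotes either the optimistic or the pessimistic coding capacity for vanishing error probability.

**(4.4) Theorem** *(Intensity channels without peak limit).* *For every channel $g$ we have $C\ge C_{\rm w}(g,m^2)$. For the ideal low-pass channel with $s=m^2/(N_0W)\ge e$,*
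$$W\log(1+s)\le C\le W\log s+W\eta(s).$$

*Proof:* The lower bounds follow from Theorem 3.1, since $\rho(A,m)\to m$ as $A\to\infty$. By Fano's inequality, it remains to bound $\limsup J_T/T$ for the present constraint. The signal energy is now unbounded, so we replace Lemma 2.7 by a direct comparison.

(i) *Comparison with a periodic channel.* Fix $\beta>0$ and put
$$W'=(1+\beta)W,\qquad W''=(1+\beta/2)W,\qquad g_*=(1+\beta)\,2/N_0 .$$
Let $\phi\ge0$ be an even Schwartz function with integral one whose Fourier transform is supported in $[-1,1]$. Put $L=\sqrt T$ and $T'=T+L$. Let $\tilde g$ be the convolution of $g_*\mathbf 1_{[-W'',W'']}$ with $L\phi(L\,\cdot)$. For large $T$ we have $g\le\tilde g\le g_*$, and the rapid decay of $\phi$ gives
$$\sum_{|k|>W'T'}\tilde g(k/T')=O(T^{-2}).$$

For $x\in L^2(0,T)$, the Schwartz function $\tilde g|X|^2$ has an inverse Fourier transform supported in $[-T',T']$. Poisson summation yields
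$$\langle x,G_Tx\rangle\le\int\tilde g|X|^2\,df=T'\sum_{k\in\mathbb Z}\tilde g(k/T')\,|\hat x_k|^2,$$
where the $\hat x_k$ refer to the period $T'$.

(ii) *Evaluation.* We apply Lemma 2.6(i) to this inequality. Since $|\hat x_k|\le m$, the indices with $|k|>n:=\lfloor W'T'\rfloor$ contribute $o(1)$ nats by Lemma 2.6(ii). The index $0$ contributes $O(\log T)$. The remaining carriers are dominated by those of Lemma 3.2 with
$$\sigma_k^2=\frac1{T'g_*}\le\frac{m^2}{2ns}.$$
The mutual information of a finitely valued input depends continuously on its values. By truncation we may thus assume that the input is bounded by some $A\ge m$. By (3), Lemma 3.2 applies with $r=m$, and its bound does not depend on $A$. Hence $\limsup J_T/T\le W'(\log s+\eta(s))$. Let $\beta\downarrow0$. ∎

Finally, consider the complex baseband channel. Signals are complex, $g$ need not be even, and the white noise has law $\mathcal{CN}(0,1)$ in each complex coordinate. The water-filling capacity $C_{\rm w}^{\mathbb C}(g,P)$ is the supremum of $\int_{\mathbb R}\log(1+gS)\,df$ over $S\ge0$ with $\int_{\mathbb R}S\,df\le P$.

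**(4.5) Theorem** *(Constant envelope).* *Every rate below $C_{\rm w}^{\mathbb C}(g,a^2/2)$ is achievable with codewords that satisfy $|x(t)|=a$ throughout their duration.*

*Proof:* The periodic channel is (4) with $k\in\mathbb Z$. Let $u_{-n},\dots,u_n$ satisfy $\sum|u_k|^2<a^2/2$. Apply Lemma 2.10(ii) to the $2n+1$ numbers $u_k/a$ and put
$$x(t)=a\,z^{-n-1}\omega(z),\qquad z=e^{2\pi it/T}.$$
Then $|x|=a$, and for $|k|\le n$ the difference $\hat x_k-u_k$ depends only on $u_{-n},\dots,u_{k-1}$.

Repeat the proof of Theorem 3.1 with this map in place of (9), with $S$ supported in $[-B,B]$, and with the budget $2\int_{\mathbb R}S<a^2$. It gives $\liminf J_T^\circ/T\ge C_{\rm w}^{\mathbb C}(g,a^2/2)$ for constant-envelope inputs.

The proof of Lemma 2.7 does not use that $g$ is even. Lemmas 2.5 and 2.6 apply to the underlying real Hilbert space, with the operators multiplied by two. Lemmas 2.7 and 2.6(iii) transfer the bound to $J_T$, and Lemma 2.5 provides the codes. ∎

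## V. DISCUSSION AND SUMMARY OF CONTRIBUTIONS

The coding theorems in [1], [2] identify capacity with a limit of information quantities. For the amplitude-constrained Gaussian channel we have located this limit within 3.92 dB of water-filling, for all channels of Definition 2.1 and at every SNR. We have also shown that this constant is optimal. For low-pass channels the high-SNR behavior is determined exactly, which closes the gap between [5], [7] and [6]. By Lemma 2.8, the bounds with a finite peak limit hold for every fixed error probability in $(0,1)$ and along all block lengths.

The achievability proof does not try to suppress the distortion caused by limiting. It arranges the distortion so that the receiver can compute it from carriers it has already decoded. Inequality (8) shows that the only resource consumed is the total power of the data symbols. This is why every water-filling allocation is available.

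Several questions remain open. We do not determine the capacity at finite SNR. We also do not determine the limiting penalty for band-pass filters or for filters with polynomial roll-off, where Theorem 3.1 only bounds it. We do not know whether the factor two in Theorem 4.5 is optimal. Finally, our signals have spectral components outside the passband, as the model of [5] permits. Shannon's problem [3], in which they are forbidden, requires other methods.

## APPENDIX A. PROOFS OF LEMMAS

**(A.1) Proof of Lemma 2.5.** First let $\mathcal S$ be finite. Let $p$ be an optimal input law and $Q$ its output law. The information density depends only on the projection $y$ of the output onto the span of $\mathcal S$:
$$i(s,y)=\langle s,y\rangle-\tfrac12\|s\|^2-\log\sum_{s'}p(s')\,e^{\langle s',y\rangle-\|s'\|^2/2}.$$
By the Kuhn–Tucker conditions, its mean given the input $s$ is at most $J$, with equality if $p(s)>0$. Its gradient in $y$ is $s$ minus a convex combination of elements of $\mathcal S$, so it has norm at most $2R$. By the Gaussian Poincaré inequality, its variance given $s$ is at most $4R^2$.

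Let $v>0$. Feinstein's lemma [1, Lem. 2.22] provides a code of any size $M$ with maximal error at most
$$Me^{-(J-v)}+\mathrm P(i\le J-v)\le Me^{-(J-v)}+4R^2/v^2 .$$
With $v=(R+1)\sqrt{8/\epsilon}$ we obtain $\log M^*\ge J-v-\log(4/\epsilon)$.

Conversely, if $B_j$ is a decoding set of a code with maximal error $\epsilon$, then
$$1-\epsilon\le e^{J+v}Q(B_j)+4R^2/v^2 .$$
Take $v=(R+1)\sqrt{8/(1-\epsilon)}$ and sum over $j$. This gives $\log M^*\le J+v+\log\big(2/(1-\epsilon)\big)$.

For infinite $\mathcal S$, both $J$ and $M^*$ are suprema over finite subsets. ∎

**(A.2) Proof of Lemma 2.6.** The quantity $I_G(\xi)$ depends on $G$ only through the Gram matrix $\langle x,Gx'\rangle$ of the values of $\xi$. The observation for $G+D$ is thus equivalent to two conditionally independent observations, one for $G$ and one for $D$. This proves (i).

Let $d_j$ be the eigenvalues of $D$, and let $p_j$ be the second moments of the corresponding coordinates of $\xi$. Then $I_D(\xi)\le\frac12\sum_j\log(1+d_jp_j)$. The inequality $\log(1+v)\le v$ gives (ii).

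The inequality $\log(1+v)\le\sqrt v$ and the Cauchy–Schwarz inequality give $I_D(\xi)\le\frac12\sqrt{\Lambda\operatorname{tr}D}$. Take $D=|G-G'|$. Since $G\le G'+D$ and $G'\le G+D$, assertion (iii) follows from (i). ∎

**(A.3) Proof of Lemma 2.7.** We work in complex $L^2$ and allow any real $g\in L^1$. Both operators are linear in $g$. For $g\ge0$ both are positive with trace $lT\int g$, so in general both have trace norm at most $lT\|g\|_1$. Since step functions are dense in $L^1$, it suffices to treat $g=\mathbf 1_{[u,v]}$.

In this case $G=G_{lT}$ satisfies $0\le G\le1$. Let $\Pi$ be the projection onto the exponentials with $k/T\in[u,v]$ in each of the $l$ blocks, and let $\Pi^\perp=1-\Pi$. The rank of $\Pi$ is $lT(v-u)+O(l)$, and $\Pi$ differs from $G_T^\circ\oplus\dots\oplus G_T^\circ$ by $O(l)$ in trace norm.

For such an exponential $e_k$, normalized, we have
$$1-\langle e_k,Ge_k\rangle=\int_{\mathbb R\setminus[Tu,Tv]}\frac{\sin^2\pi(y-k)}{\pi^2(y-k)^2}\,dy\le\min\Big\{1,\frac1{\operatorname{dist}(k,\{Tu,Tv\})}\Big\}.$$
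Summation gives $\operatorname{tr}\Pi(1-G)\Pi=O(l\log T)$. Since $\operatorname{tr}G=lT(v-u)$, also $\operatorname{tr}\Pi^\perp G\Pi^\perp=O(l\log T)$. The Cauchy–Schwarz inequality for Hilbert–Schmidt norms gives
$$\|\Pi G\Pi^\perp\|_{\rm tr}\le\big(\operatorname{tr}\Pi G\Pi\cdot\operatorname{tr}\Pi^\perp G\Pi^\perp\big)^{1/2}=O\big(l\sqrt{T\log T}\big).$$
Adding the four blocks shows $\|G-\Pi\|_{\rm tr}=O(l\sqrt{T\log T})$, uniformly in $l$. ∎

**(A.4) Proof of Lemma 2.8.** Admissible inputs have energy at most $A^2T$. Lemma 2.5 with $R^2=\|g\|_\infty A^2T$ gives $\log M^*(T,\epsilon)=J_T+O(\sqrt T)$. Lemmas 2.6(iii) and 2.7 give
$$|J_T-J_T^\circ|\le\tfrac12AT\sqrt{\delta(T)}.$$

Concatenations of admissible signals are admissible. The same two lemmas, applied to $l$ independent blocks, give
$$J_{lT}\ge lJ_T^\circ-\tfrac12AlT\sqrt{\delta(T)} .$$
Padding with zeros shows that $J_T$ is nondecreasing in $T$. Hence, for every $T$,
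$$\liminf_{t\to\infty}\frac{J_t}t\ge\frac{J_T^\circ}T-\tfrac12A\sqrt{\delta(T)}.$$
Letting $T\to\infty$ shows that the three limits exist and agree. They are finite by Lemma 2.6(ii). The argument is identical for two-level signals.

The first part of (5) follows from Lemma 2.6(i). For the second part let $p_k=\mathrm E|\hat\xi_k|^2$. Parseval's identity for $\xi-A/2$ gives $2\sum_{k\ge1}p_k\le A^2/4$. Let $\bar g$ and $S$ have the values $g_k$ and $Tp_k$ on $\Delta_k$ for $k\ge1$, and let both vanish on $\Delta_0$. By (4),
$$\frac1TI_{G_T^\circ}(\xi)\le\int_0^\infty\log(1+\bar gS)\,df+o(1)\le C_{\rm w}(g,A^2/4)+\int_0^\infty\sqrt{|\bar g-g|\,S}\,df+o(1).$$
Since $\bar g\to g$ in $L^1(0,\infty)$, the Cauchy–Schwarz inequality shows that the last integral tends to zero uniformly in $\xi$. ∎

## REFERENCES

[1] M. Mittelbach and E. A. Jorswieck, "Coding theorem and converse for abstract channels with time structure and memory," arXiv preprint, 2015.

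[2] T. T. Kadota and A. D. Wyner, "Coding theorem for stationary, asymptotically memoryless, continuous-time channels," *Ann. Math. Statist.*, vol. 43, 1972.

[3] C. E. Shannon, "A mathematical theory of communication," *Bell Syst. Tech. J.*, vol. 27, 1948.

[4] R. G. Gallager, *Information Theory and Reliable Communication*. Wiley, 1968.

[5] L. H. Ozarow, A. D. Wyner, and J. Ziv, "Achievable rates for a constrained Gaussian channel," *IEEE Trans. Inf. Theory*, vol. 34, 1988.

[6] S. Shamai (Shitz) and I. Bar-David, "Upper bounds on capacity for a constrained Gaussian channel," *IEEE Trans. Inf. Theory*, vol. 35, 1989.

[7] M. Peleg and S. Shamai (Shitz), arXiv preprint on improved achievable rates for bipolar signaling over the band-limited Gaussian channel (cited from memory).

[8] C. Heegard and L. Ozarow, "Bounding the capacity of saturation recording: The Lorentz model and applications," *IEEE J. Sel. Areas Commun.*, vol. 10, 1992.

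[9] A. Lapidoth, S. M. Moser, and M. A. Wigger, "On the capacity of free-space optical intensity channels," *IEEE Trans. Inf. Theory*, vol. 55, 2009.

[10] L. Li, S. M. Moser, L. Wang, and M. Wigger, "On the capacity of MIMO optical wireless channels," *IEEE Trans. Inf. Theory*, vol. 66, 2020.

[11] I. Schur, "Über Potenzreihen, die im Innern des Einheitskreises beschränkt sind," *J. Reine Angew. Math.*, vol. 147, 1917.

[12] M. G. Krein and A. A. Nudelman, *The Markov Moment Problem and Extremal Problems*. Amer. Math. Soc., 1977.

[13] H. Dette and W. J. Studden, *The Theory of Canonical Moments with Applications in Statistics, Probability, and Analysis*. Wiley, 1997.

[14] B. F. Logan, "Click modulation," *AT&T Bell Lab. Tech. J.*, vol. 63, 1984.

[15] K. de Leeuw, J.-P. Kahane, and Y. Katznelson, "Sur les coefficients de Fourier des fonctions continues," *C. R. Acad. Sci. Paris*, vol. 285, 1977.

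[16] J. J. F. Fournier, "On a theorem of Paley and the Littlewood conjecture," *Ark. Mat.*, vol. 17, 1979.

[17] Q. Wang et al., "Layered ACO-OFDM for intensity-modulated direct-detection optical wireless transmission," *Opt. Express*, vol. 23, 2015.

[18] Y. Polyanskiy and S. Verdú, "Empirical distribution of good channel codes with nonvanishing error probability," *IEEE Trans. Inf. Theory*, vol. 60, 2014.
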